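\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[letterpaper,hmargin=1.125in,vmargin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Tr}{\mathcal T}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Id}{Id}

\title[Gaussian concentration for three sets]{Sharp Gaussian concentration for three fibres of a nonexpansive map}
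\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large three subsets of Gaussian space can be when their mutual distances are prescribed. In every dimension at least two, the only extremal triples are the fibres over the vertices of the metric projection onto a planar triangle. This extends the Borell--Sudakov--Tsirelson inequality from two sets to three. Its limit at small distances is the Gaussian double-bubble inequality, with arbitrary surface tensions obeying the strict triangle inequalities. The proof is a three-point maximum principle for the heat equation and uses no regularity theory. In contrast with the two-set inequality, the result does not follow from the curvature-dimension condition: even its exponential rate fails on weighted surfaces satisfying $\CD(1,\infty)$.
\end{abstract}
\maketitle

\section{Introduction}

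Klartag proposed to treat isoperimetric problems with several constraints by means of vector-valued nonexpansive maps, just as problems with one constraint are treated by distance functions \cite[Chapter~6]{Kl}. His two conjectures on the leaves of such maps, mass balance and inheritance of curvature bounds, are both false \cite{Ci2,Ci3}. The underlying question remains: what is the sharp concentration inequality for such a map? We answer it for three fibres under the Gaussian measure, which is the first case that does not reduce to a scalar function. We also show that the answer is not determined by the curvature-dimension condition.

Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. Let $A_1,A_2,A_3\subset\R^n$ be Borel sets with
\begin{equation}\label{eq:sep}
\dist(A_i,A_j)\ge d_{ij}\quad\text{for }i<j,
\end{equation}
where $d=(d_{12},d_{13},d_{23})$ lists the side lengths of a nondegenerate triangle. By Kirszbraun's theorem, \eqref{eq:sep} holds precisely when some $1$-Lipschitz map $u:\R^n\to\R^2$ sends the three sets to the three vertices of this triangle. We ask which triples of measures $(\gamma_n(A_i))_{i}$ can occur.

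For two sets the answer is the Gaussian isoperimetric inequality \cite{Bo1,ST}. The extremal sets are two half-spaces, that is, the fibres over the endpoints of the metric projection onto a segment. Now let $T\subset\R^2$ be a triangle with vertices $w_1,w_2,w_3$, and let $P_T$ be the metric projection onto $T$. Its fibres over the vertices are the cones
\begin{equation}\label{eq:cones}
K_i(T)=P_T^{-1}(w_i)=w_i+N_i,\qquad
N_i=\{z\in\R^2\mid\ip{z}{w_i-w_j}\ge0\text{ for all }j\}.
\end{equation}
They satisfy $\dist(K_i(T),K_j(T))=\norm{w_i-w_j}$. The rest of the plane consists of $T$ and three half-strips, and is filled by the positive-dimensional isometric leaves of $P_T$.

\subsection{The three-set inequality}

Our first theorem says that these cones dominate all other configurations.

\begin{maintheorem}[Concentration for three sets]\label{thm:A}
Let $n\ge1$, and let $A_1,A_2,A_3\subset\R^n$ be Borel sets of positive measure satisfying \eqref{eq:sep}. Then there are a triangle $T\subset\R^2$ with side lengths $d_{ij}$ and a number $\theta\ge1$ such that
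\[
\gamma_2(K_i(T))=\theta\,\gamma_n(A_i)\quad\text{for }i=1,2,3.
\]
\end{maintheorem}

For $n\ge2$, cylinders over the cones satisfy \eqref{eq:sep}. Hence Theorem~\ref{thm:A} describes all attainable triples of positive measures. The extremal sets are unique.

\begin{maintheorem}[Equality cases]\label{thm:B}
Let $T$ be a triangle with side lengths $d_{ij}$. Suppose that $A_1,A_2,A_3\subset\R^n$ satisfy \eqref{eq:sep} and that $\gamma_n(A_i)\ge\gamma_2(K_i(T))$ for every $i$. Then $n\ge2$, and there is a linear map $\pi:\R^n\to\R^2$ with $\pi\pi^*=\Id$ such that $A_i=\pi^{-1}(K_i(T))$ up to null sets.
\end{maintheorem}

When all three distances are at least $r$, we obtain the sharp bound
\begin{equation}\label{eq:equal}
\min_i\gamma_n(A_i)\le\mathbb P\bigl(\zeta_1\ge r/2,\ \zeta_2\ge r/2\bigr)\le e^{-r^2/6},
\end{equation}
where $\zeta_1,\zeta_2$ are standard Gaussian variables with correlation $1/2$; see Corollary~\ref{cor:equal}. The two-set inequality gives only $\mathbb P(\zeta_1\ge r/2)$, which has exponential rate $r^2/8$. Letting the distances tend to zero yields the Gaussian double-bubble inequality, with surface tensions proportional to $d_{ij}$; see Corollary~\ref{cor:bubble}.

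For two sets, the inequality at positive distance follows from the perimeter inequality by integration. This argument is not available for three sets: after a partition is shrunk, its cells no longer touch, and the double-bubble inequality does not apply to them. We work at positive distance throughout. We evaluate the heat flows of the three indicator functions at three \emph{different} points $x_1,x_2,x_3$, and deduct $\norm{x_i-x_j}$ from the available distance $d_{ij}$. A function measuring the violation of Theorem~\ref{thm:A} then satisfies a degenerate parabolic equation whose right-hand side is a sum of squares, see \eqref{eq:key}. Both theorems follow from this identity.

\subsection{The curvature-dimension condition}

A complete weighted Riemannian manifold $(M,g,\mu)$, with a probability measure $\mu=e^{-\rho}\,\mathrm{vol}_g$, satisfies $\CD(1,\infty)$ if $\Ric+D^2\rho\ge g$. The two-set inequality holds on every such space \cite{BL}. Theorem~\ref{thm:A} extends to the Euclidean examples, by Corollary~\ref{cor:logconcave}, but not to curved ones.

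\begin{maintheorem}[Failure under the curvature-dimension condition]\label{thm:C}
For every $\epsilon>0$ there is a complete weighted surface satisfying $\CD(1,\infty)$ with the following property. For every $q\ge2$ and all sufficiently large $r$, it contains $q$ sets at mutual distances at least $r$, each of measure at least $e^{-(1+\epsilon)r^2/8}$.
\end{maintheorem}

Thus \eqref{eq:equal} fails under $\CD(1,\infty)$. At the exponential scale, this condition gives no better bound for any fixed number of sets than it gives for two.

\subsection{Relation to previous work}

The largest mutual distance between sets of prescribed measures is Gromov's separation distance \cite[Chapter~$3\frac12$]{Gr}. For more than two sets it has been estimated in terms of higher eigenvalues \cite{CGY,FS,GH}. Theorem~\ref{thm:A} computes it for three sets in Gaussian space. We know of no earlier exact determination in this space for more than two sets.

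Perimeter problems with several constraints are much better understood. Milman and Neeman proved the Gaussian multi-bubble conjecture \cite{MN1} and developed the structure theory in $\R^n$ and on spheres \cite{MN2}. Proofs of Sullivan's conjecture in these two spaces have recently appeared \cite{Wa,S1,S2,S3}. These results concern cells that touch. The equal-tension case of Corollary~\ref{cor:bubble} is the double-bubble case of \cite{MN1}, whose proof uses the regularity of minimising clusters. The weighted graph Laplacian in \eqref{eq:L} is the analogue, at positive distance, of the matrix that governs the Hessian of the model profile in \cite{MN1}.

Our use of a maximum principle at several points is inspired by Borell's proof of Ehrhard's inequality \cite{Bo2}; see also \cite{BH,AC}. Formula \eqref{eq:dH} is a version of Slepian's identity \cite{Sl}. Apart from It\^o's formula, the only substantial external input to Theorems~\ref{thm:A} and~\ref{thm:B} is the two-set inequality.

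We do not prove the analogous statement for four or more sets. Remark~\ref{rem:four} identifies the step that does not extend.

Section~\ref{sec:model} studies the model configurations. Section~\ref{sec:max} proves Theorem~\ref{thm:A}, and Section~\ref{sec:equality} proves Theorem~\ref{thm:B}. Section~\ref{sec:cons} derives the corollaries, and Section~\ref{sec:failure} proves Theorem~\ref{thm:C}.

\section{The overlap function}\label{sec:model}

Indices range over $\{1,2,3\}$, and pairs such as $\ell_{ij}$ are unordered. For vectors we write $w_{ij}=w_i-w_j$. Let $\varphi$ be the density of $\gamma_2$. Let $\Tr$ be the set of triples $\ell=(\ell_{12},\ell_{13},\ell_{23})$ of nonnegative numbers satisfying the weak triangle inequalities.

\subsection{Model configurations}

For $\ell\in\Tr$ choose $w_1,w_2,w_3\in\R^2$ with $\norm{w_{ij}}=\ell_{ij}$. For $\alpha\in[0,\infty)^3$ put
\begin{equation}\label{eq:H}
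H(\ell,\alpha)=\int_{\R^2}\min_i\alpha_i\varphi(z+w_i)\dd z.
\end{equation}
The value does not depend on the choice of the points. The function $H$ is continuous. It is concave and positively homogeneous of degree one in $\alpha$, and it vanishes precisely when some $\alpha_i$ is zero.

Suppose that all $\ell_{ij}$ and all $\alpha_i$ are positive. Let $C_i$ be the set on which the $i$-th term attains the minimum in \eqref{eq:H}. Explicitly,
\begin{equation}\label{eq:cells}
C_i=\Bigl\{z\in\R^2\Bigm|\ip{z}{w_{ij}}\ge\log\frac{\alpha_i}{\alpha_j}-\frac{\norm{w_i}^2-\norm{w_j}^2}{2}\text{ for all }j\Bigr\}.
\end{equation}
These sets overlap in null sets. Hence $H$ is differentiable in $\alpha$, with
\begin{equation}\label{eq:grad}
\partial_{\alpha_i}H=\gamma_2(w_i+C_i).
\end{equation}
If the points $w_i$ are not collinear, there is a unique point $z_0$ at which all the inequalities in \eqref{eq:cells} are equalities. Then $C_i=z_0+N_i$, and
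\begin{equation}\label{eq:gradT}
\partial_{\alpha_i}H=\gamma_2(K_i(T)),\quad\text{where $T$ has vertices $z_0+w_i$.}
\end{equation}
Every point $z_0\in\R^2$ arises from some $\alpha$.

We call $(\ell,\alpha)$ \emph{regular} if all its entries are positive and every $C_i$ has positive measure. If $\ell$ is nondegenerate, its \emph{stratum} is the set of nondegenerate triples. If $\ell_{ik}=\ell_{ij}+\ell_{jk}$, its stratum is the set of positive triples satisfying the same equality. All derivatives in $\ell$ are taken within the stratum. For a regular pair define
\begin{equation}\label{eq:L}
a_{ij}=\int_{C_i\cap C_j}\alpha_i\varphi(z+w_i)\dd\Hh^1(z),\qquad
L(h,k)=\sum_{i<j}\frac{a_{ij}}{\ell_{ij}}(h_i-h_j)(k_i-k_j),
\end{equation}
where $h,k\in\R^3$. Note that $a_{ij}=a_{ji}$.

\begin{lemma}[Derivatives of the overlap]\label{lem:H}
Let $(\ell,\alpha)$ be regular. If $\ell$ is nondegenerate, all $a_{ij}$ are positive. If $\ell_{ik}=\ell_{ij}+\ell_{jk}$, then $a_{ij},a_{jk}>0$ and $a_{ik}=0$. In both cases $H$ is smooth near $(\ell,\alpha)$ within the stratum, and
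\begin{align}
D_\ell H(\dot\ell)&=-\sum_{i<j}a_{ij}\dot\ell_{ij},\label{eq:dH}\\
\sum_{i,j}\alpha_ih_i\,\alpha_jh_j\,\partial_{\alpha_i}\partial_{\alpha_j}H&=-L(h,h).\label{eq:d2H}
\end{align}
\end{lemma}

\begin{proof}
In the nondegenerate case the sets $C_i$ are three cones with a common vertex. In the collinear case they are two half-planes separated by the strip $C_j$, which has positive width. Their sides depend smoothly on the data. This proves the assertions about $a_{ij}$ and about smoothness.

The outer normal of $C_i$ on $C_i\cap C_j$ is $-w_{ij}/\ell_{ij}$. Differentiation under the integral sign and the divergence theorem give
\[
D_{w_i}H=\int_{C_i}\alpha_iD\varphi(z+w_i)\dd z=-\sum_{j\ne i}a_{ij}\frac{w_{ij}}{\ell_{ij}},
\]
which is \eqref{eq:dH}. By \eqref{eq:cells}, multiplying $\alpha_j$ by $e^s$ moves the side $C_i\cap C_j$ of $C_i$ outwards by $s/\ell_{ij}$. Thus \eqref{eq:grad} gives $\alpha_i\alpha_j\partial_{\alpha_i}\partial_{\alpha_j}H=a_{ij}/\ell_{ij}$ for $i\ne j$. Homogeneity gives $\sum_j\alpha_j\partial_{\alpha_i}\partial_{\alpha_j}H=0$, and \eqref{eq:d2H} follows.
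\end{proof}

\subsection{The defining function}

Let $S=\{\alpha\in[0,\infty)^3\mid\sum_i\alpha_i=1\}$. For $m\in\R^3$ and $\ell\in\Tr$ put
\begin{equation}\label{eq:Z}
Z(m,\ell)=\min_{\alpha\in S}\bigl(\ip{\alpha}{m}-H(\ell,\alpha)\bigr).
\end{equation}
This function is continuous. We shall prove that $Z(m,d)\le0$ whenever $m$ is the triple of measures of sets satisfying \eqref{eq:sep}.

\begin{lemma}[Derivatives at a zero]\label{lem:Z}
Suppose that $Z(m^0,\ell^0)=0$ and that all entries of $m^0$ and $\ell^0$ are positive. For $(m,\ell)$ near $(m^0,\ell^0)$, with $\ell$ in the stratum of $\ell^0$, the minimiser $\alpha$ in \eqref{eq:Z} is unique and $(\ell,\alpha)$ is regular. Both $\alpha$ and $Z$ are smooth there, and $m^0=D_\alpha H(\ell^0,\alpha)$ at $(m^0,\ell^0)$.

Given $\xi\in\R^3$, let $h=h(\xi)$ be the unique element of $\alpha^\perp\subset\R^3$ such that
\begin{equation}\label{eq:h}
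L(h,k)=\sum_i\alpha_i\xi_ik_i\quad\text{for all }k\in\alpha^\perp.
\end{equation}
Then
\begin{equation}\label{eq:dZ}
D_mZ(\xi)=\ip{\alpha}{\xi},\qquad
D_\ell Z(\dot\ell)=\sum_{i<j}a_{ij}\dot\ell_{ij},\qquad
D_m\alpha_i(\xi)=-\alpha_ih_i,
\end{equation}
and $D^2_mZ(\xi,\xi)=-L(h,h)$.
\end{lemma}

\begin{proof}
On the boundary of $S$ we have $H=0$ and $\ip{\alpha}{m^0}>0$. So a minimiser $\alpha$ for $(m^0,\ell^0)$ has positive entries. By homogeneity, the function $\ip{\cdot}{m^0}-H(\ell^0,\cdot)$ is nonnegative on the whole orthant. It vanishes at $\alpha$, so $m^0=D_\alpha H(\ell^0,\alpha)$. By \eqref{eq:grad}, the pair $(\ell^0,\alpha)$ is regular.

By Lemma~\ref{lem:H}, the kernel of $L$ consists of the constant vectors, so $L$ is positive definite on $\alpha^\perp$. The tangent vectors of $S$ at $\alpha$ are the vectors $(\alpha_ik_i)_i$ with $k\in\alpha^\perp$. Thus, by \eqref{eq:d2H}, the convex function minimised in \eqref{eq:Z} has positive definite Hessian at $\alpha$. The implicit function theorem and convexity give uniqueness and smoothness near $(m^0,\ell^0)$.

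The first two formulae in \eqref{eq:dZ} follow from minimality of $\alpha$ and from \eqref{eq:dH}. Differentiating the condition that $m-D_\alpha H$ annihilates the tangent space of $S$ gives the third formula. Finally, $D_m^2Z(\xi,\xi)=-\sum_i\alpha_ih_i\xi_i=-L(h,h)$ by \eqref{eq:h}.
\end{proof}

We shall need the two-set inequality in a matching form.

\begin{lemma}[Two sets]\label{lem:two}
Let $A,B\subset\R^n$ be disjoint Borel sets, and let $w,w'\in\R^2$ satisfy $\norm{w-w'}\le\dist(A,B)$. Then there are $\beta,\beta'\ge0$ with $\beta+\beta'=1$ such that
\[
\beta\gamma_n(A)+\beta'\gamma_n(B)\le\int_{\R^2}\min\{\beta\varphi(z+w),\beta'\varphi(z+w')\}\dd z.
\]
\end{lemma}

\begin{proof}
If one of the sets is null, put all the weight on it. If $w=w'$, take $\beta=\beta'$. Otherwise let $\delta=\norm{w-w'}$, let $\Phi$ be the distribution function of $\gamma_1$, and write $\gamma_n(A)=\Phi(s)$. The Gaussian isoperimetric inequality \cite{Bo1,ST} states that the open $\delta$-neighbourhood of $A$ has measure at least $\Phi(s+\delta)$. Hence $\gamma_n(B)\le1-\Phi(s+\delta)$. Choose the weights so that $\beta\Phi'(s)=\beta'\Phi'(s+\delta)$. The integral then equals $\beta\Phi(s)+\beta'(1-\Phi(s+\delta))$.
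\end{proof}

\section{The three-point maximum principle}\label{sec:max}

\subsection{A sum of squares}

Let $A_1,A_2,A_3\subset\R^n$ be Borel, and let $\eta\ge0$. For $x\in\R^n$ and $t>0$ put
\[
f_i(x,t)=\gamma_n\bigl(t^{-1/2}(A_i-x)\bigr)-\eta(1+t).
\]
These functions are smooth and satisfy $\frac12\Delta f_i-\partial_tf_i=\eta$. For $\mathbf x=(x_1,x_2,x_3)\in(\R^n)^3$ and $\ell\in\Tr$ define
\begin{equation}\label{eq:U}
U(\mathbf x,\ell,t)=Z\Bigl(\bigl(f_i(x_i,t)\bigr)_{i=1}^3,\ t^{-1/2}\ell\Bigr).
\end{equation}
Call $(\mathbf x,\ell,t)$ a \emph{regular zero} if $U$ vanishes there and all the numbers $f_i(x_i,t)$ and $\ell_{ij}$ are positive. Near a regular zero, Lemma~\ref{lem:Z} shows that $U$ is smooth within the stratum. There we write $\bar\ell=t^{-1/2}\ell$, and we evaluate $\alpha$, $a_{ij}$ and $L$ at the arguments of $Z$ in \eqref{eq:U}.

We introduce two operators near a regular zero. The first is the Laplacian under simultaneous translation,
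\[
\Delta_{\mathrm{s}}U=\Delta_e\,U(x_1+e,x_2+e,x_3+e,\ell,t)\big|_{e=0},\qquad e\in\R^n.
\]
For the second, define $y_1,y_2,y_3\in\R^n$ as follows. For $1\le p\le n$, the $p$-th coordinates of these three vectors form the triple $h(\xi)$ of \eqref{eq:h}, with $\xi_i=\partial_pf_i(x_i,t)$. Let $Y$ denote differentiation in the direction
\begin{equation}\label{eq:Y}
\dot x_i=y_i,\qquad\dot\ell_{ij}=-\norm{y_{ij}}\quad\text{whenever }a_{ij}>0.
\end{equation}
If $\ell$ is nondegenerate, this prescribes all three rates $\dot\ell_{ij}$. If $\ell_{ik}=\ell_{ij}+\ell_{jk}$, we put $\dot\ell_{ik}=\dot\ell_{ij}+\dot\ell_{jk}$, so that the direction is tangent to the stratum. In that case $\dot\ell_{ik}\le-\norm{y_{ik}}$ by the triangle inequality. Therefore, in both cases,
\begin{equation}\label{eq:budget}
\dot\ell_{ij}+\norm{\dot x_i-\dot x_j}\le0\quad\text{for all }i<j.
\end{equation}

\begin{lemma}[The main identity]\label{lem:key}
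Near a regular zero,
\begin{equation}\label{eq:key}
\Bigl(\frac12\Delta_{\mathrm{s}}-\partial_t+Y\Bigr)U
=\eta+\frac12\sum_{i<j}\frac{a_{ij}}{\bar\ell_{ij}}\Bigl(\norm{y_{ij}}-\frac{\bar\ell_{ij}}{\sqrt t}\Bigr)^2.
\end{equation}
\end{lemma}

\begin{proof}
Taking $k=h$ in \eqref{eq:h} and summing over the coordinates, we get
\[
\Theta:=\sum_{i<j}\frac{a_{ij}}{\bar\ell_{ij}}\norm{y_{ij}}^2=\sum_i\alpha_i\ip{Df_i}{y_i}.
\]
The chain rule and Lemma~\ref{lem:Z} give
\begin{align*}
\Delta_{\mathrm{s}}U&=\sum_i\alpha_i\Delta f_i-\Theta,\\
\partial_tU&=\sum_i\alpha_i\partial_tf_i-\frac1{2t}\sum_{i<j}a_{ij}\bar\ell_{ij},\\
YU&=\Theta-\frac1{\sqrt t}\sum_{i<j}a_{ij}\norm{y_{ij}}.
\end{align*}
Since $\sum_i\alpha_i=1$, the left-hand side of \eqref{eq:key} equals
\[
\eta+\frac\Theta2-\frac1{\sqrt t}\sum_{i<j}a_{ij}\norm{y_{ij}}+\frac1{2t}\sum_{i<j}a_{ij}\bar\ell_{ij},
\]
which is the right-hand side.
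\end{proof}

\subsection{Proof of the inequality}

The next statement allows collinear triples as well.

\begin{theorem}[Dual form]\label{thm:dual}
Let $d\in\Tr$ have positive entries, and let $A_1,A_2,A_3\subset\R^n$ be Borel sets satisfying \eqref{eq:sep}. Then
\[
Z\bigl((\gamma_n(A_i))_{i=1}^3,d\bigr)\le0.
\]
\end{theorem}

\begin{proof}
If some $A_i$ is null, take for $\alpha$ the $i$-th vertex of $S$. Otherwise, intersect the sets with a large ball and multiply $d$ by a factor slightly smaller than one. By continuity of $Z$, we may thus assume that the sets are bounded and nonempty, and that
\begin{equation}\label{eq:margin}
\dist(A_i,A_j)\ge d_{ij}+\epsilon\quad\text{for some }\epsilon>0.
\end{equation}
Fix $\eta>0$, define $U$ by \eqref{eq:U}, and put
\[
\mathcal D=\{(\mathbf x,\ell)\in(\R^n)^3\times\Tr\mid\ell_{ij}+\norm{x_i-x_j}\le d_{ij}\text{ for all }i<j\}.
\]
We claim that $U<0$ on $\mathcal D\times(0,1]$. Evaluating at $\mathbf x=0$, $\ell=d$, $t=1$ and letting $\eta$ tend to zero then proves the theorem. Suppose that the claim is false.

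\medskip
\textbf{Step 1: a first zero exists.}

Choose $R$ such that $\gamma_n(\{z\mid\norm z\ge R\})<\eta$. Suppose that $U\ge0$ at a point of $\mathcal D\times(0,1]$. Testing \eqref{eq:Z} at the vertices of $S$ gives $f_i(x_i,t)\ge0$ for every $i$. Hence $\dist(x_i,A_i)\le R\sqrt t$. In particular, $\mathbf x$ lies in a fixed bounded set. Moreover,
\[
d_{12}+\epsilon\le\norm{x_1-x_2}+2R\sqrt t\le d_{12}+2R\sqrt t,
\]
so $t\ge(\epsilon/2R)^2$. The set $\{U\ge0\}\cap(\mathcal D\times(0,1])$ is therefore compact. Choose a point $(\mathbf x,\ell,t)$ of this set with the least value of $t$. Then $U<0$ on $\mathcal D\times(0,t)$. By continuity, $U\le0$ on $\mathcal D\times\{t\}$ and $U(\mathbf x,\ell,t)=0$.

\medskip
\textbf{Step 2: this zero is regular.}

Put $B_i=t^{-1/2}(A_i-x_i)$ and $m_i=f_i(x_i,t)$, so that $0\le m_i<\gamma_n(B_i)$. Choose $w_i\in\R^2$ with $\norm{w_{ij}}=\bar\ell_{ij}$. By \eqref{eq:margin} and the definition of $\mathcal D$, we have $\dist(B_i,B_j)>\bar\ell_{ij}$. In particular, the sets $B_i$ are disjoint. Since $U=0$, homogeneity gives
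\begin{equation}\label{eq:viol}
\ip{\alpha}{m}\ge H(\bar\ell,\alpha)\quad\text{for all }\alpha\in[0,\infty)^3.
\end{equation}

Suppose that $m_1=0$. Letting $\alpha_1$ tend to infinity in \eqref{eq:viol}, we obtain
\[
\beta m_2+\beta'm_3\ge\int_{\R^2}\min\{\beta\varphi(z+w_2),\beta'\varphi(z+w_3)\}\dd z\quad\text{for all }\beta,\beta'\ge0.
\]
As $m_i<\gamma_n(B_i)$, this contradicts Lemma~\ref{lem:two} for the sets $B_2$ and $B_3$.

Suppose next that $\ell_{12}=0$, so that $w_1=w_2$. Taking $\alpha=(\beta,\beta,\beta')$ in \eqref{eq:viol} gives the same inequality with $m_1+m_2$ in place of $m_2$. Since $m_1+m_2<\gamma_n(B_1\cup B_2)$, this contradicts Lemma~\ref{lem:two} for $B_1\cup B_2$ and $B_3$. The other indices are treated in the same way. Thus all $m_i$ and all $\ell_{ij}$ are positive.

\medskip
\textbf{Step 3: the contradiction.}

Simultaneous translations preserve $\mathcal D$, so $\Delta_{\mathrm{s}}U\le0$ at $(\mathbf x,\ell,t)$. Minimality of $t$ gives $\partial_tU\ge0$. By \eqref{eq:budget}, a short segment issuing from $(\mathbf x,\ell)$ in the direction \eqref{eq:Y} lies in $\mathcal D$. Hence $YU\le0$. The left-hand side of \eqref{eq:key} is therefore nonpositive, whereas the right-hand side is at least $\eta>0$.
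\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $m_i=\gamma_n(A_i)>0$ and
\[
\theta=\max_{\alpha\in S}\frac{H(d,\alpha)}{\ip{\alpha}{m}}.
\]
Theorem~\ref{thm:dual} gives $\theta\ge1$. Since $H$ vanishes on the boundary of $S$, the maximum is attained at a point $\alpha$ with positive entries. The quotient is invariant under scaling of $\alpha$, so its full gradient vanishes there. This means that $D_\alpha H(d,\alpha)=\theta m$. Now apply \eqref{eq:gradT}.
\end{proof}

\begin{remark}[Four or more sets]\label{rem:four}
The computation in Lemma~\ref{lem:key} works for any number of sets at a nondegenerate simplex. The number three matters in \eqref{eq:budget}, at degenerate configurations. For three collinear points, one pair has weight $a_{ik}=0$, and its distance can be shortened at no cost. For a triangle with a fourth point inside it, all six weights may be positive. Shortening the six distances at the rates \eqref{eq:Y} may then produce a metric that is not Euclidean. We have not overcome this obstacle.
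\end{remark}

\section{Equality cases}\label{sec:equality}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $w_i$ be the vertices of $T$, and put $m_i^*=\gamma_2(K_i(T))$ and $m_i=\gamma_n(A_i)$. By \eqref{eq:gradT}, we have $m^*=D_\alpha H(d,\alpha^*)$, where $\alpha^*\in S$ corresponds to $z_0=0$. Concavity and homogeneity give $H(d,\alpha)\le\ip{\alpha}{m^*}$ for all $\alpha$, with equality at $\alpha^*$. Thus $Z(m^*,d)=0$. Since $m\ge m^*$, Theorem~\ref{thm:dual} gives $Z(m,d)=0$. At the minimiser $\alpha$, whose entries are positive, we get $\ip{\alpha}{m}=H(d,\alpha)\le\ip{\alpha}{m^*}$. Hence $m=m^*$ and $\alpha=\alpha^*$.

Define $U$ by \eqref{eq:U} with $\eta=0$. Applying Theorem~\ref{thm:dual} to the sets $t^{-1/2}(A_i-x_i)$, we obtain
\begin{equation}\label{eq:Uneg}
U(\mathbf x,\ell,t)\le0\quad\text{whenever }t>0,\ \ell\in\Tr\text{ and }0<\ell_{ij}\le d_{ij}-\norm{x_i-x_j}.
\end{equation}
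For $x\in\R^n$ write $\sigma(x)=((x,x,x),d,1)$, and let $E=\{x\in\R^n\mid U(\sigma(x))=0\}$. This set is closed and contains the origin. All $f_i$ are positive, so $\sigma(x)$ is a regular zero for every $x\in E$.

\medskip
\textbf{Step 1: the set $E$ is open.}

Fix $x_0\in E$. Choose a compact neighbourhood $\mathcal N$ of $\sigma(x_0)$ on which $\ell$ is nondegenerate and Lemma~\ref{lem:key} applies. Let $W$ be a standard Brownian motion in $\R^n$. Starting from $\sigma(x_0)$, solve
\[
dx_i=dW+y_i\dd s,\qquad d\ell_{ij}=-\norm{y_{ij}}\dd s,\qquad dt=-ds,
\]
up to the first exit time from $\mathcal N$. The coefficients are bounded and Lipschitz on $\mathcal N$. The same Brownian motion drives all three points, so \eqref{eq:budget} shows that $\ell_{ij}+\norm{x_i-x_j}\le d_{ij}$ along the solution. Hence $U\le0$ along the solution, by \eqref{eq:Uneg}. By It\^o's formula and \eqref{eq:key}, the stopped process $U$ is a bounded submartingale. It starts at zero, so it vanishes identically, almost surely.

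Fix a sufficiently small vector $e\in\R^n$, and let $\delta>0$ be small. With positive probability, $\norm{W_s-se/\delta}\le\delta$ for all $s\in[0,\delta]$. On this event the solution stays in $\mathcal N$ up to time $\delta$. At that time it is within $C\delta$ of $\sigma(x_0+e)$, where $C$ does not depend on $\delta$. Thus $\sigma(x_0+e)$ is a limit of zeros of $U$, and $x_0+e\in E$. Consequently, $E$ is open, and so $E=\R^n$.

\medskip
\textbf{Step 2: the weights are log-affine.}

At every point $\sigma(x)$ we now have $\Delta_{\mathrm{s}}U=0$. By \eqref{eq:Uneg}, we also have $\partial_tU=0$ and $YU\le0$. Since all $a_{ij}$ are positive, \eqref{eq:key} forces $\norm{y_{ij}}=d_{ij}$.

Let $\alpha(x)$ be the minimiser at $\sigma(x)$. The last formula in \eqref{eq:dZ} gives
\[
D\log\frac{\alpha_i}{\alpha_j}=-y_{ij}.
\]
Thus $\log(\alpha_i/\alpha_j)$ is a smooth function on $\R^n$ whose gradient has constant length. Such a function is affine. Indeed, suppose that $\norm{D\psi}=1$ on $\R^n$, fix $x$, and put $\nu=D\psi(x)$. The gradient curve through $x$ is a line, so $\psi(x+s\nu)=\psi(x)+s$ for all $s\in\R$. The Lipschitz bound then gives, for every $x'$ and every $s>0$,
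\[
s-\norm{x+s\nu-x'}\le\psi(x')-\psi(x)\le\norm{x-s\nu-x'}-s.
\]
Both bounds tend to $\ip{\nu}{x'-x}$ as $s$ tends to infinity.

\medskip
\textbf{Step 3: identification of the sets.}

The vectors $y_{ij}$ are therefore constant, and they are the sides of a triangle congruent to $T$. Hence $n\ge2$, and there is a linear map $\pi:\R^n\to\R^2$ with $\pi\pi^*=\Id$ and $\pi^*w_{ij}=y_{ij}$. By \eqref{eq:cells} and Step~2, the point $z_0$ associated with $\alpha(x)$ is $-\pi x$. Lemma~\ref{lem:Z} and \eqref{eq:gradT} now give
\[
\gamma_n(A_i-x)=\gamma_2(K_i(T)-\pi x)=\gamma_n\bigl(\pi^{-1}(K_i(T))-x\bigr)\quad\text{for all }x\in\R^n.
\]
Convolution with the Gaussian density is injective on bounded functions. So $A_i$ and $\pi^{-1}(K_i(T))$ agree up to a null set.
\end{proof}

\section{Consequences}\label{sec:cons}

\begin{corollary}[Equal distances]\label{cor:equal}
If three Borel subsets of $\R^n$ are at mutual distances at least $r>0$, then \eqref{eq:equal} holds. The first inequality in \eqref{eq:equal} is attained for every $n\ge2$.
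\end{corollary}

\begin{proof}
Let $T$ be an equilateral triangle of side $r$ centred at the origin. The three cones $K_i(T)$ have the same measure $p$. Each is the intersection of two half-planes at distance $r/2$ from the origin, whose unit normals have scalar product $1/2$. Thus $p=\mathbb P(\zeta_1\ge r/2,\ \zeta_2\ge r/2)$. If all three sets had measure greater than $p$, Theorem~\ref{thm:B} would be contradicted. Finally, $K_i(T)$ lies in a half-plane at distance $r/\sqrt3$ from the origin, so $p\le e^{-r^2/6}$.
\end{proof}

For the next corollary, fix a nondegenerate triangle with vertices $w_i$ and side lengths $d_{ij}$, and let $N_i$ be as in \eqref{eq:cones}. For a Borel partition $\Omega=(\Omega_1,\Omega_2,\Omega_3)$ of $\R^n$, put
\[
P_d(\Omega)=\liminf_{\epsilon\downarrow0}\frac1\epsilon\sum_{i<j}\gamma_n\bigl(\{x\in\Omega_j\mid\dist(x,\Omega_i)<\epsilon d_{ij}\}\bigr).
\]
This is the Minkowski form of the Gaussian perimeter with surface tensions $d_{ij}$. For a polyhedral partition, it is the sum over $i<j$ of $d_{ij}$ times the Gaussian area of the interface between $\Omega_i$ and $\Omega_j$.

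\begin{corollary}[Double bubbles with surface tensions]\label{cor:bubble}
Suppose that all $v_i=\gamma_n(\Omega_i)$ are positive and that $P_d(\Omega)<\infty$. Then there is a unique $z\in\R^2$ with $\gamma_2(z+N_i)=v_i$ for all $i$, and
\[
P_d(\Omega)\ge\sum_{i<j}d_{ij}\int_{z+(N_i\cap N_j)}\varphi\dd\Hh^1.
\]
\end{corollary}

\begin{proof}
Let $\epsilon$ tend to zero along a sequence realising the lower limit. Put
\[
A_j^\epsilon=\{x\in\Omega_j\mid\dist(x,\Omega_i)\ge\epsilon d_{ij}\text{ for all }i<j\}.
\]
These sets are at mutual distances at least $\epsilon d_{ij}$. The complement of their union has measure at most $\epsilon P_d(\Omega)+o(\epsilon)$. In particular, $\gamma_n(A_i^\epsilon)$ tends to $v_i$. Theorem~\ref{thm:A} and rotation invariance give points $z_\epsilon$ such that
\[
\gamma_2(z_\epsilon+\epsilon w_i+N_i)\ge\gamma_n(A_i^\epsilon)\quad\text{for all }i.
\]
The points $z_\epsilon$ are bounded, since otherwise one of the left-hand sides would tend to zero along a subsequence. Let $z$ be a cluster point, and pass to a subsequence converging to it. Then $\gamma_2(z+N_i)\ge v_i$ for all $i$. Equality holds, because both triples sum to one. The point $z$ is unique: if $z'\ne z$, then $z'-z\in N_i$ for some $i$, and $z'+N_i$ has smaller measure than $z+N_i$.

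The complement of the three cones $z_\epsilon+\epsilon w_i+N_i$ also has measure at most $\epsilon P_d(\Omega)+o(\epsilon)$. It contains three disjoint open half-strips of widths $\epsilon d_{ij}$, which converge to the rays $z+(N_i\cap N_j)$. Divide by $\epsilon$ and pass to the limit.
\end{proof}

\begin{corollary}[Uniformly log-concave measures]\label{cor:logconcave}
Let $\mu=e^{-\rho}\dd x$ be a probability measure on $\R^n$ such that $\rho-\kappa\norm{\cdot}^2/2$ is convex, where $\kappa>0$. Let $A_1,A_2,A_3$ be Borel sets of positive $\mu$-measure satisfying \eqref{eq:sep}. Then there is a triangle $T$ with side lengths $\sqrt\kappa\,d_{ij}$ such that $\mu(A_i)\le\gamma_2(K_i(T))$ for all $i$.
\end{corollary}

\begin{proof}
Caffarelli's contraction theorem \cite{Ca} provides a $\kappa^{-1/2}$-Lipschitz map that pushes $\gamma_n$ forward to $\mu$. Apply Theorem~\ref{thm:A} to the inverse images of the sets $A_i$.
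\end{proof}

\section{Failure under the curvature-dimension condition}\label{sec:failure}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose $c>0$ with $c^2<\epsilon$. Let $(M,g)$ be the hyperbolic plane of curvature $-c^2$, fix $o\in M$, and put
\[
\rho(x)=\frac{1+c^2}{2}\dist(x,o)^2+\log\mathcal Z,
\]
where the constant $\mathcal Z$ makes $\mu=e^{-\rho}\,\mathrm{vol}_g$ a probability measure. In nonpositive curvature, the Hessian of $\frac12\dist(\cdot,o)^2$ is at least $g$. Hence
\[
\Ric+D^2\rho\ge-c^2g+(1+c^2)g=g,
\]
and $\CD(1,\infty)$ holds.

Fix $q\ge2$. Place $q$ points at distance $R$ from $o$, in equally spaced directions. Hyperbolic trigonometry shows that the distance $D$ between any two of them satisfies
\[
\sinh(cD/2)\ge\sin(\pi/q)\sinh(cR).
\]
Thus $D\ge2R-C$ for all $R\ge1$, where $C$ depends only on $c$ and $q$. Take $R=(r+C+2)/2$. The unit balls about the $q$ points are then at mutual distances at least $r$. Each has measure at least
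\[
C'\exp\Bigl(-\frac{1+c^2}{2}(R+1)^2\Bigr)=\exp\Bigl(-\frac{1+c^2}{8}r^2-O(r)\Bigr),
\]
where $C'>0$ depends only on $c$. Since $c^2<\epsilon$, this exceeds $e^{-(1+\epsilon)r^2/8}$ for all large $r$.
\end{proof}

For $\epsilon<1/3$ and $q=3$, these sets violate \eqref{eq:equal}. The proof of Theorem~\ref{thm:A} uses simultaneous translations, which preserve all three distances at once. A lower bound on the Bakry--\'Emery tensor provides no substitute for them.

\end{document}
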